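\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\eu}{\mathsf{eu}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
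\DeclareMathOperator{\Sing}{SS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Koszulity, characters and wall crossing maps]{Koszulity, characters and wall crossing maps for quantized quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the category $\cO$ of a quantized Nakajima quiver variety with finitely many torus fixed points is standard Koszul at every rational parameter. Its characters and its wall crossing bijections are computed by a combinatorial procedure, and they coincide with those of explicit other quiver varieties at an integral parameter.
\end{abstract}

\maketitle

\section{Introduction}

A Nakajima quiver variety $X$ is quantized by algebras obtained from a Weyl algebra by Hamiltonian reduction, which depend on a parameter $\lambda$. When a one-dimensional torus acts on $X$ with finitely many fixed points, Braden, Licata, Proudfoot and Webster \cite{BLPW} have attached to each quantization a highest weight category $\cO_\lambda$, whose simple objects are labelled by the fixed points. For a cyclic quiver with a one-dimensional framing, one recovers the category $\cO$ of a rational Cherednik algebra of type $G(l,1,n)$, and the fixed points are the $l$-partitions of $n$.

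One would like to know whether $\cO_\lambda$ is Koszul, as conjectured in \cite[\S 5]{BLPW}, what the characters of its simple objects are, and how these objects are permuted when the parameter crosses a wall. For the Cherednik algebras, the first two questions were settled in \cite{RSVV,SVV,LoVV,WeR}. The third was settled by Losev \cite{LoS} and by Jacon and Lecouvey \cite{JL}, who identified wall crossing maps with explicit crystal isomorphisms. In finite type $A$ one is reduced to the parabolic category $\cO$ of \cite{BGS}. For other quivers, Webster \cite{We1,We2} has obtained Koszulity and the characters when $\lambda$ is \emph{integral}. This is a strong restriction: for the Hilbert scheme of the plane, it only gives the semisimple categories. At other parameters, Bezrukavnikov and Losev \cite{BL} have counted finite dimensional modules, and Losev has described some blocks for the Jordan quiver \cite{LoG} and constructed gradings by reduction modulo a prime \cite{LoM}. To our knowledge, Koszulity and the characters were not known in general, for instance for cyclic quivers with arbitrary framing or in types $D$ and $E$.

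The purpose of this paper is to answer the three questions for every quiver variety with finitely many fixed points and every rational $\lambda$.
\begin{itemize}
\item The category $\cO_\lambda$ is standard Koszul (Theorem \ref{koszul}).
\item Its graded characters are the coefficients of a canonical basis, which is computed from an explicit formula (Theorem \ref{main}). They are those of a disjoint union of other quiver varieties \emph{at the parameter $0$} (Corollary \ref{endo}).
\item The same holds for the wall crossing bijections (Theorem \ref{wall}).
\end{itemize}
The new quiver varieties are built from the roots which are integral for $\lambda$ in a covering of the quiver. For the Hilbert scheme, this construction is the decomposition of a partition into its core and its quotient. The reduction is analogous to the passage to the integral Weyl group in \cite{Soe,LY}. However, we only obtain it for graded characters and bijections, not as an equivalence of categories. We do not treat irrational parameters.

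Following Webster, we work with twisted $D$-modules on the space of representations of the quiver, and we induce from the fixed loci of cocharacters. The main point is that the standard objects of $\cO_\lambda$ are themselves induced, for any $\lambda$. Extensions from a standard object are then computed by hyperbolic restriction. They are pure by a theorem of Braden \cite{Br}, and purity gives Koszulity as in \cite{BGS}. For the characters, we adapt Lusztig's construction of the canonical basis \cite{Lu1,Lu2} and the algorithm of Lascoux, Leclerc and Thibon \cite{LLT}.

We first review the category $\cO_\lambda$ and construct the new quiver. We then describe the standard objects and prove Koszulity. The last section gives the combinatorial procedure and applies it to the wall crossing maps.

\section{Quiver varieties and graded representations}

We first recall the facts we need on the category $\cO$, then study the fixed points by means of a covering of the quiver.

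\subsection{The category $\cO$}

Let $Q$ be a finite quiver with vertex set $I$. Loops are allowed. For $u,u'\in\Z^I$, we set
\[
\langle u,u'\rangle=\sum_{i\in I}u_iu'_i-\sum_{h:i\to j}u_iu'_j,\qquad (u,u')=\langle u,u'\rangle+\langle u',u\rangle ,
\]
and we write $\alpha_i$ for the coordinate vectors. For $u\in\N^I$, let $R_u$ be the space of representations of dimension $u$ and let $G_u=\prod_i GL(u_i)$. The space $W_u=T^*R_u$ parametrizes representations of the double quiver, and $\mu_u$ is its moment map. The same notation is used for other quivers.

Fix $v\in\N^I$ and a vertex $\infty$ with $v_\infty=1$. This is Crawley-Boevey's way of encoding a framing. We write $R=R_v$, $W=W_v$ and $G=\prod_{i\neq\infty}GL(v_i)\simeq G_v/\C^\times$, with Lie algebra $\mathfrak g$ and moment map $\mu:W\to\mathfrak g^*$.

Choose $\theta\in\Z^I$ with $\theta\cdot v=0$ and $\theta\cdot u\ne0$ for $0<u<v$, and view it as a character of $G$. A point of $W$ is \emph{semistable} if some function of weight $\theta^m$, with $m>0$, does not vanish on it. Equivalently, $\theta\cdot u\le 0$ for the dimension $u$ of each subrepresentation. The group $G$ acts freely on the semistable points. The quiver variety $X$ is the quotient of the semistable locus of $\mu^{-1}(0)$. It is projective over $X_0=\mu^{-1}(0)/\!/G$.

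Finally, we give each arrow $h$ a weight $\nu_h\in\Z$. This defines an action $\nu$ of $\C^\times$ on $R$, hence on $W$, $X$ and $X_0$.

\begin{condition}\label{cond}
From now on we assume that:
\begin{enumerate}
\item the fixed locus $X^\nu$ is finite and non empty,
\item $\lambda\in\Q^I$ and $\lambda\cdot v=0$,
\item the map $\mu$ is flat.
\end{enumerate}
\end{condition}

\begin{remark}
The last assumption does not restrict the variety. The reflection isomorphisms of Lusztig, Maffei and Nakajima are compatible with $\nu$ and with the quantizations \cite[\S 2]{BL}. They reduce us to the case where $v$ is a coordinate vector or lies in the fundamental region. (If a reflection at $\infty$ is needed, then $\infty$ has a neighbour of dimension $1$, which we take as the new distinguished vertex.) Since $v_\infty=1$, the map $\mu$ is then flat \cite{Su}, see also \cite[Theorems 1.1 and 8.1]{CB}.
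\end{remark}

Let $D$ be the algebra of differential operators on $R$. For $x\in\mathfrak g$, write $x_R\in D$ for the associated vector field and $\lambda(x)=\sum_i\lambda_i\operatorname{tr}x_i$. A \emph{$\lambda$-module} is a finitely generated $D$-module with a compatible rational action of $G$ whose differential is $x\mapsto x_R-\lambda(x)$. Its singular support $\Sing(M)$ lies in $\mu^{-1}(0)$, and $M$ is \emph{unstable} if $\Sing(M)$ has no semistable point. The quotient of the category of $\lambda$-modules by the unstable ones is the category of coherent modules over the quantization of $X$ of parameter $\lambda$ \cite[\S 2]{BL}.

Twisting by a character of $G$ changes none of this, so we replace $\lambda$ by $\lambda+m\theta$ with $m\gg0$. Set
\[
\cQ=D/D\{x_R-\lambda(x)\mid x\in\mathfrak g\},\qquad \cA=\cQ^G,\qquad \pi M=M^G .
\]
Let $\eu\in D^G$ be the vector field which generates $\nu$. A module is \emph{monodromic} if $\eu$ acts on it locally finitely. For $p\in X^\nu$, let $X_p$ be the set of points which flow to $p$ under $\nu(t)$ as $t\to0$. We shall use the following results.
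\begin{itemize}
\item[(O1)] The map $X\to X_0$ is surjective. The algebra $\cA$ has finite global dimension, and the quotient functor $\pi$ kills exactly the unstable modules \cite{BL,BPW,MN}. Hence a finitely generated $\cA$-module has a support in $X$.
\item[(O2)] The finitely generated monodromic $\cA$-modules supported on $\bigcup_pX_p$ form a highest weight category $\cO_\lambda$. Its poset is $X^\nu$, with the order $\preceq$ generated by the relations $p'\in\overline{X_p}$. The support of the simple object $L_p$ contains $X_p$ and lies in $\bigcup_{p'\preceq p}X_{p'}$ \cite[\S 5]{BLPW}.
\item[(O3)] The functor $D^b(\cO_\lambda)\to D^b(\cA\text{-mod})$ is fully faithful \cite{BLPW,LoO}.
\end{itemize}
We denote by $\Delta_p$ and $\nabla_p$ the standard and costandard objects. Singular supports are taken for the order filtration. On $\cO_\lambda$ the Bernstein filtration gives the same supports, because the Euler vector field of $R$ acts locally finitely.

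\subsection{Gradings and fixed points}

The \emph{covering quiver} $\widetilde Q$ has vertex set $\widetilde I=I\times\Z$, and an arrow $(i,k)\to(j,k-\nu_h)$ for each arrow $h:i\to j$ and each $k$. For a finitely supported $u\in\N^{\widetilde I}$, we define $\overline u\in\N^I$ and the shifts $u[k]$ by
\[
\overline u_i=\sum_l u_{i,l},\qquad u[k]_{i,l}=u_{i,l-k}.
\]
We write $\lambda\cdot u$ and $\theta\cdot u$ for $\lambda\cdot\overline u$ and $\theta\cdot\overline u$. We say that $u$ is \emph{small} if $\overline u\le v$, and that it is a \emph{grading} if $\overline u=v$ and $u_{\infty,0}=1$. All roots below are positive roots.

A grading $p$ defines a cocharacter $\gamma_p$ of $G$, which acts by $t^k$ in degree $k$. The fixed locus of $\xi_p=\gamma_p\nu$ in $W$ is $W_p$.

\begin{lemma}\label{small}
Let $u\neq0$ be small. Then $(u,u)\ge2$, with equality if and only if $u$ is a root. The group $G_u$ has finitely many orbits on $R_u$. If $u$ is a root, the unique indecomposable representation of dimension $u$ has an open orbit and its automorphism group is $\C^\times$.
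\end{lemma}

\begin{proof}
The fibre of $X\to X_0$ over a fixed point is projective and non empty, so it contains a fixed point. Thus $X_0^\nu$ is finite. It is stable under dilations, so it is $\{0\}$.

A point of $\mu_u^{-1}(0)$, extended by zero, is a point of $\mu^{-1}(0)$ fixed by some $\gamma\nu$. It is therefore nilpotent. Hence the support of $u$ carries no loop, and $\mu_u^{-1}(0)$ is Lusztig's nilpotent variety, of dimension $\dim R_u$ \cite[\S 12]{Lu1}. Since the scalars act trivially, this dimension is at least $2\dim R_u-\dim G_u+1$. We get $\frac12(u,u)=\dim G_u-\dim R_u\ge1$.

In particular all small roots are real. Conversely, assume that $(u,u)=2$ and that $u$ is not a coordinate vector. Choose a vertex $i$ in its support with $(u,\alpha_i)>0$. The inequality applied to $u-\alpha_i$ gives $(u,\alpha_i)=1$. So $s_iu=u-\alpha_i$ is a root by induction, and so is $u$.

By Kac's theorem \cite{Kac}, there is one indecomposable for each small root and no other indecomposable of small dimension. So there are finitely many orbits. If $u$ is a root, the stabilizer of the open orbit has dimension $\frac12(u,u)=1$, which gives the last claim.
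\end{proof}

The fixed locus $X^\nu$ is the disjoint union, over the gradings $p$, of the quiver varieties of $\widetilde Q$ of dimension $p$. Such a variety is non empty if and only if $p$ is a root, and it is then connected of dimension $2-(p,p)$ \cite{CB,CBV}. \emph{We can thus identify $X^\nu$ with the set of gradings which are roots.} For $p\in X^\nu$, the semistable locus of $\mu_p^{-1}(0)$ is a single orbit, and we pick a point $x_p$ in it. We set
\[
c(p)=-\langle\theta,\gamma_p\rangle .
\]

\begin{lemma}\label{order}
Let $p\in X^\nu$, and let $x\in\mu^{-1}(0)$ be a semistable point such that $x_0=\lim_{t\to0}\xi_p(t)x$ exists. Then the image of $x$ in $X$ lies in $X_p$, or in some $X_{p'}$ with $c(p')<c(p)$. In particular, $p'\prec p$ implies $c(p')<c(p)$.
\end{lemma}

\begin{proof}
The image of $x$ in $X_0$ has a limit under $\nu$. By properness, its image in $X$ lies in some $X_{p'}$. Choose a function $f$ of weight $\theta^m$, homogeneous for $\nu$, with $f(x_{p'})\ne0$. Then $f(x)\ne0$. As $\xi_{p'}$ fixes $x_{p'}$, the weight of $f$ for $\nu$ is $mc(p')$, and so
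\[
f(\xi_p(t)x)=t^{m(c(p)-c(p'))}f(x).
\]
Thus $c(p')\le c(p)$. If equality holds, then $x_0$ is semistable and $p'=p$.

The union of the $G$-translates of the attracting space of $\xi_p$ is closed, because this space is stable under a parabolic subgroup. It contains the preimage of $\overline{X_p}$, which gives the last claim.
\end{proof}

\subsection{The quiver attached to $\lambda$}\label{newquiver}

A root $\beta$ of $\widetilde Q$ is \emph{integral} if $\lambda\cdot\beta\in\Z$. Every $p\in X^\nu$ is integral.

\begin{definition}
Let $\Pi$ be the set of small integral roots of $\widetilde Q$ which are not sums of two or more integral roots.
\end{definition}

\begin{lemma}\label{Pi}
\begin{enumerate}
\item We have $(\beta,\beta')\le0$ for distinct $\beta,\beta'\in\Pi$. So $\Pi$ is a symmetric Cartan datum.
\item A small vector is in at most one way a sum of elements of $\Pi$. The small integral roots are exactly the roots of the Cartan datum $\Pi$ whose sum is small, and these roots are real.
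\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\beta-\beta'=u-u'$, where $u,u'\ge0$ have disjoint supports. Then $(u,u')\le0$, so $4-2(\beta,\beta')\ge(u,u)+(u',u')$. Suppose $(\beta,\beta')>0$. By Lemma \ref{small}, one of $u,u'$ is zero and the other is a root. This root is integral, which contradicts the definition of $\Pi$.

(2) Two different expressions would give a nonzero small vector $u$ which is the sum of two families of elements of $\Pi$ with no common member. By (1) we would have $(u,u)\le0$, which is impossible. The argument of Lemma \ref{small} shows that the roots of $\Pi$ with small sum are the vectors of norm $2$, as it does for $\widetilde Q$. It remains to observe that each small integral root is a sum of elements of $\Pi$.
\end{proof}

The group $\Z$ acts freely on $\Pi$ by shifts, with finitely many orbits. Choose representatives $\beta_a$, indexed by a totally ordered set $I_\lambda$. If $\overline{\beta_a}$ involves $\infty$, we take the representative which involves $(\infty,0)$.

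\begin{definition}
The quiver $Q_\lambda$ has vertex set $I_\lambda$. It has $-(\beta_a,\beta_b[-k])$ arrows of weight $k$ from $a$ to $b$, whenever $a<b$ and $k\in\Z$, or $a=b$ and $k>0$.
\end{definition}

The covering quiver of $Q_\lambda$ has vertex set $\Pi$, and its symmetric form is the one of Lemma \ref{Pi}. Let $\mathcal N$ be the set of $n\in\N^{I_\lambda}$ such that $\sum_an_a\overline{\beta_a}=v$. For $n\in\mathcal N$, exactly one vertex $a$ in the support of $n$ involves $\infty$, and $n_a=1$. We take it as the distinguished vertex. Let $X^n$ be the quiver variety of $Q_\lambda$ of dimension $n$ for the stability parameter $(\theta\cdot\beta_a)_a$. The weights of the arrows define an action on $X^n$, also denoted by $\nu$.

\begin{proposition}\label{fixed}
We have $X^\nu=\bigsqcup_{n\in\mathcal N}(X^n)^\nu$. Each non empty $X^n$ satisfies Condition \ref{cond} for the parameter $0$.
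\end{proposition}

\begin{proof}
The first claim, and the finiteness of $(X^n)^\nu$, follow from Lemma \ref{Pi}. By \cite[Theorem 1.1]{CB}, the map $\mu$ is flat if and only if
\[
2-(v,v)\ge\sum_t\bigl(2-(v^t,v^t)\bigr)
\]
for every decomposition of $v$ as a sum of nonzero vectors $v^t\in\N^I$. The map $n\mapsto\sum n_a\overline{\beta_a}$ preserves the symmetric forms, since $(\overline u,\overline{u'})=\sum_k(u,u'[k])$ for both coverings. So $n$ inherits these inequalities from $v$.
\end{proof}

\begin{example}\label{jordan}
Let $Q$ have a vertex $1$ with a loop of weight $1$, and $r$ arrows from $1$ to $\infty$ whose weights are far apart. Take $v_1=N$. Then $X$ is the Gieseker space of rank $r$ and charge $N$. Let $e\le N$ be the denominator of $\lambda_1$. The elements of $\Pi$ which do not involve $\infty$ are the shifts of
\[
\beta=\alpha_{1,0}+\alpha_{1,1}+\cdots+\alpha_{1,e-1}.
\]
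We have $(\overline\beta,\overline\beta)=0$, and $(\overline\beta,\overline{\beta'})=-er$ for any other $\beta'\in\Pi$. So each $X^n$ is the product of an affine space and a Gieseker space of rank $er$. When $r=1$, the fixed points are the partitions of $N$, the roots $\beta'$ are the $e$-cores, and Proposition \ref{fixed} is the decomposition into core and quotient.
\end{example}

\section{Description of the standard objects and Koszulity}

In this section we compute the functors $\Ext^i(\Delta_p,-)$ on the space $R$, where weights are available.

\subsection{Induction and restriction}

We work in the bounded derived category of $\lambda$-twisted $D$-modules on the stack $[R/G]$. The finitely generated objects of its heart are the $\lambda$-modules, and $H^i$ denotes cohomology for this $t$-structure.

Let $\xi=\gamma\nu^m$ be a cocharacter of $G\times\C^\times$. We indicate by subscripts the sums of weight spaces for $\xi$, and the corresponding subgroups. Thus $G_{\ge0}$ is a parabolic subgroup with Levi subgroup $G_0$, and we have maps
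\[
[R_0/G_0]\xleftarrow{\ a\ }[R_{\ge0}/G_{\ge0}]\xrightarrow{\ b\ }[R/G].
\]
Let $\T$ be the virtual representation $R-\mathfrak g$. The map $b$ is projective, and $a$ is smooth of relative dimension $\delta=\dim\T_{>0}$. We set
\[
\Ind_\xi=b_*a^![-\delta],\qquad\Res_\xi=a_*b^![-\delta].
\]
Then $\Ind_\xi$ is left adjoint to $\Res_\xi$. It is transitive, and it commutes with duality on holonomic complexes. Let $N$ be a simple module of geometric origin. By the decomposition theorem and the hard Lefschetz theorem \cite{BBD}, $\Ind_\xi N$ is a direct sum of shifts of simple modules, and $H^i\Ind_\xi N\simeq H^{-i}\Ind_\xi N$.

The same definitions apply to a cocharacter of $G_u$ acting on $R_u$, for the quiver $\widetilde Q$. Replacing $G$ by $G_v$ only multiplies all the stacks by $B\C^\times$, and does not affect cohomology modules.

\begin{lemma}\label{support}
\begin{enumerate}
\item If $N$ is holonomic, each point of $\Sing(H^i\Ind_\xi N)$ is conjugate to a point of $W_{\ge0}$. If $m\neq0$, the module $H^i\Ind_\xi N$ is monodromic.
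\item If $M$ is a monodromic $\lambda$-module, then $H^i\Res_\xi M$ is a direct sum of $\lambda$-modules with singular support in $\Sing(M)\cap W_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim is the usual estimate for a smooth inverse image followed by a proper direct image. For the second, $\xi$ acts trivially on $R_0$. So $N$ is equivariant for $G_0\times\C^\times$ up to a twist, and both maps are $\nu$-equivariant.

(2) The generalized eigenspaces of $\eu$ provide a grading of $M$ compatible with $\nu$ and with $G$. So $\xi$ acts on $M$. Let $\mathfrak w\subset D$ be the span of the linear functions and of the constant vector fields of positive weight. Its elements commute with each other and with the differential operators on $R_0$. Up to a shift, the inverse image of $\Res_\xi M$ on $R_0$ is the Koszul complex $\Lambda^\bullet\mathfrak w^*\otimes M$.

Filter this complex by means of an invariant good filtration of $M$. We obtain the Koszul complex of $\gr M$, whose cohomology is a finitely generated $\C[W_{\ge0}]$-module supported on $\Sing(M)\cap W_{\ge0}$. Each weight space of this module is finitely generated over $\C[W_0]$. Its support lies in the projection of $\Sing(M)\cap W_{\ge0}$ to $W_0$. This projection is $\Sing(M)\cap W_0$, since $\Sing(M)$ is closed and stable under $\xi$. Finally, the Koszul complex is the direct sum of its weight spaces.
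\end{proof}

The next lemma is a Mackey formula. We include the proof to fix the shifts, and refer to \cite{Lu2,BH} for other versions.

\begin{lemma}\label{mackey}
Let $\xi$ and $\xi'$ take values in the same maximal torus. Then $\Res_{\xi'}\Ind_\xi N$ is an iterated extension of the complexes
\[
\Ind_{w\xi}\Res_{\xi'}(wN)[-d_w].
\]
Here $w$ runs over the double cosets of the Weyl group modulo the Weyl groups of the two Levi subgroups. The restriction goes from $R^{w\xi}$ to $R^{w\xi}\cap R^{\xi'}$, and the induction goes from this space to $R^{\xi'}$. The integer $d_w$ is the dimension of the part of $\T$ on which the weights of $w\xi$ and $\xi'$ have strictly opposite signs.
\end{lemma}

\begin{proof}
By base change, $\Res_{\xi'}\Ind_\xi$ is computed on the fibre product of the two maps $b$. We stratify it by the Bruhat decomposition. Fix $w$, and write $\tau_{+-}$, $\tau_{+0}$, etc.\ for the dimensions of the parts of $\T$ on which $w\xi$ and $\xi'$ have the indicated signs.

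The stratum of $w$ is the quotient of the part of $R$ where both weights are non negative by the corresponding subgroup of $G$. Forgetting the parts where both weights are positive, we get a map $\phi$ onto the correspondence which computes $\Ind_{w\xi}\Res_{\xi'}$. It is smooth of relative dimension $\tau_{++}$, and its fibres are quotients of affine spaces by unipotent groups. Hence $\phi_*\phi^!$ is the shift $[2\tau_{++}]$.

The total shift on the stratum is therefore
\[
2\tau_{++}-(\tau_{++}+\tau_{+0}+\tau_{+-})-(\tau_{++}+\tau_{0+}+\tau_{-+}).
\]
The shift in $\Ind_{w\xi}\Res_{\xi'}$ is $-\tau_{+0}-\tau_{0+}$. The difference is $-\tau_{+-}-\tau_{-+}=-d_w$.
\end{proof}

\subsection{The standard objects}\label{std}

Let $u$ be small. By Lemma \ref{small}, all $\lambda$-modules on $R_u$ are regular holonomic. The stabilizer of a representation with indecomposable summands of dimensions $\beta$ and multiplicities $m_\beta$ is connected, with reductive quotient $\prod GL(m_\beta)$. So its orbit carries a $\lambda$-equivariant local system if and only if all these $\beta$ are integral. There is then a unique irreducible one, which has rank one and finite order. Consequently:
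\begin{equation}\label{count}
\begin{minipage}{0.85\textwidth}
the simple $\lambda$-modules on $R_u$ are of geometric origin, and they are indexed by the decompositions of $u$ as an unordered sum of integral roots.
\end{minipage}
\end{equation}

Let $p\in X^\nu$. We write $\Ind_p$ and $\Res_p$ for the functors attached to $\xi_p$, so that $R_0=R_p$. The quiver variety of dimension $p$ is a point. Hence the quotient of the category of $\lambda$-modules on $R_p$ by the unstable ones is the category of vector spaces. There is thus a unique simple module $S_p$ on $R_p$ with $x_p\in\Sing(S_p)$.

For $m\gg0$, the space of vectors of weight $\theta^m$ under $G_0$ has dimension $1$ in $S_p$, and it is zero in the finitely many other simple modules. This exact functor is represented by the complex
\[
\cQ_p=D(R_p)\otimes^L_{U(\mathfrak g_0)}\C_{\lambda+m\theta},
\]
whose cohomology modules have finite length. For a complex $M$ on $[R/G]$, we set
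\[
T^i_p(M)=\Hom(\Ind_p\cQ_p,M[i])=(H^i\Res_pM)^{G_0,\theta^m}.
\]
Its dimension is the multiplicity of $S_p$ in $H^i\Res_pM$. By Lemma \ref{support},
\begin{equation}\label{vanish}
T_p^\bullet(M)=0\quad\text{if $M$ is a monodromic $\lambda$-module and }x_p\notin\Sing(M).
\end{equation}

As $\mu$ is flat, $\cQ=D\otimes^L_{U(\mathfrak g)}\C_\lambda$ represents $\pi$ on the derived category. Therefore $\pi$ has the left adjoint $\pi^!=\cQ\otimes^L_\cA-$, and $\pi\pi^!$ is the identity.

\begin{theorem}\label{standard}
Let $p\in X^\nu$.
\begin{enumerate}
\item We have $\pi^!\Delta_p\simeq\Ind_p\cQ_p$. Hence $\Ext^i_\cA(\Delta_p,\pi M)\simeq T^i_p(M)$, functorially in $M$ and compatibly with long exact sequences.
\item The complex $\pi\Ind_pS_p$ is the direct sum of $L_p$ and of shifts of objects $L_{p'}$ with $c(p')<c(p)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\cO_{<p}$ be the Serre subcategory generated by the $L_{p'}$ with $c(p')<c(p)$. Let $\cO_{\le p}$ be the one generated by $\cO_{<p}$ and $L_p$. By Lemma \ref{order}, both correspond to ideals of the poset. By Lemmas \ref{order} and \ref{support} and by (O2), the cohomology of $\pi\Ind_pN$ lies in $\cO_{\le p}$ for every holonomic complex $N$.

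\emph{Step 1.} If $Y\in\cO_\lambda$, the cohomology modules of $\pi^!Y$ are monodromic. Indeed we may assume that $Y$ is simple, and graded so that $\eu-\deg$ acts by a scalar. Using a graded free resolution, we see that $\eu-\deg$ acts by the same scalar on $\operatorname{Tor}^\cA_\bullet(\cQ,Y)$.

Put $E=\Ind_p\cQ_p$ and consider the triangle $\pi^!\pi E\to E\to C$. The cohomology modules of $C$ are monodromic. They are unstable because $\pi C=0$. By (\ref{vanish}), the map $E\to C$ vanishes, so $C[-1]$ is a direct summand of $\pi^!\pi E$. But $\Hom(\pi^!\pi E,C[-1])=0$ by adjunction, and thus $C=0$. We get
\begin{equation}\label{rep}
T^i_p(M)=\Hom(\pi E,\pi M[i])
\end{equation}
for all $M$. In particular $T_p^\bullet(M)$ only depends on $\pi M$.

\emph{Step 2.} Each $L_{p'}$ is the image of the monodromic module $H^0\pi^!L_{p'}$. By (\ref{vanish}) and (O2), the functors $T^i_p$ vanish on $\cO_{<p}$. By (O3) and (\ref{rep}), $\pi E$ is an object of $D^b(\cO_{\le p})$ which is left orthogonal to $\cO_{<p}$. In a highest weight category, such an object is a direct sum of shifts of $\Delta_p$. Its multiplicity space is dual to $T^\bullet_p(L_p)$.

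\emph{Step 3.} We compute $T_p^\bullet(\Ind_pS_p)$ by Lemma \ref{mackey}. The trivial double coset gives $S_p$ in degree $0$. Any other term is induced on $R_p$ along the cocharacter $\eta=w\gamma_p-\gamma_p$ of $G_0$, which is non trivial and satisfies $\langle\theta,\eta\rangle=0$.

Suppose that a semistable point of $W_p$ has a limit under $\eta$. Since $\eta$ fixes the functions of weight $\theta^m$, the limit is semistable. It is also fixed by $\eta$, which contradicts the freeness of the action. By Lemma \ref{support}, the other terms are thus unstable. So $T_p^\bullet(\Ind_pS_p)$ has dimension $1$ and lies in degree $0$.

The complex $\pi\Ind_pS_p$ is a direct sum of shifts of simple objects of $\cO_{\le p}$, with multiplicities symmetric about degree $0$. By the previous computation and Step 2, the object $L_p$ occurs exactly once, hence in degree $0$, and $T_p^\bullet(L_p)=\C$ lies in degree $0$. This proves (2). It also gives $\pi E\simeq\Delta_p$, and then (1) follows from Step 1.
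\end{proof}

\subsection{Weights}

A highest weight category is \emph{standard Koszul} if it is the module category of a finite dimensional $\N$-graded algebra, semisimple in degree $0$, whose standard modules have linear projective resolutions and whose costandard modules have linear injective resolutions. Such an algebra is Koszul, and its Koszul dual is quasi-hereditary \cite{ADL}.

\begin{theorem}\label{koszul}
The category $\cO_\lambda$ is standard Koszul.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the finite set of simple $\lambda$-modules which occur in the complexes $\Ind_pN$, for $p\in X^\nu$ and $N$ simple. Let $\cP$ be the Serre subcategory generated by $\Sigma$.

\emph{Step 1.} The functor $\pi$ identifies the quotient of $\cP$ by its unstable objects with $\cO_\lambda$. It is fully faithful on this quotient, since $\cP$ is a Serre subcategory. Any $Y\in\cO_\lambda$ is an iterated extension of shifts of standard objects. So $H^0\pi^!Y$ lies in $\cP$ by Theorem \ref{standard}, and its image is $Y$.

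\emph{Step 2.} The modules in $\Sigma$, and the simple modules on the $R_p$, form a finite family of regular holonomic modules of geometric origin. The twist $\lambda$ has finite order. By the Riemann--Hilbert correspondence and the procedure of \cite[\S 6.1]{BBD}, we may regard $\cP$, and the categories of $\lambda$-modules on the $R_p$, as categories of $\ell$-adic perverse sheaves over the algebraic closure of a finite field. This identification is compatible with the $\delta$-functors $H^\bullet\Res_p$.

After enlarging the finite field, the Frobenius map defines exact autoequivalences $F$ of these categories, which commute with the $H^\bullet\Res_p$. Each simple object $S$ has an isomorphism $FS\simeq S$ for which it is pure of weight $0$. We fix these isomorphisms, and we let a Tate twist $(\frac12)$ accompany each shift $[1]$ in the definitions of $\Ind$ and $\Res$. Since $F$ fixes the simple objects, it preserves the unstable ones. It therefore descends to $\cO_\lambda$.

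\emph{Step 3.} The space $T^i_p(M)$ is the space of morphisms from $S_p$ to $H^i\Res_pM$ in the quotient by the unstable modules. So we have an isomorphism of $\delta$-functors $T_p^\bullet\circ F\simeq T_p^\bullet$ on $\cO_\lambda$. By Theorem \ref{standard} and (O3), $T_p^\bullet$ is the universal $\delta$-functor $\Ext^\bullet(\Delta_p,-)$. Hence this isomorphism comes from an isomorphism $F\Delta_p\simeq\Delta_p$.

Each $S\in\Sigma$ is equivariant under $\xi_p$ up to a twist, and $\Res_p$ is the hyperbolic restriction for this action. By \cite[Theorem 8]{Br}, the perverse sheaf $H^i\Res_pS$ is pure of weight $i$. We conclude that
\begin{equation}\label{pure1}
\Ext^i(\Delta_p,L_{p'})\text{ is pure of weight }i.
\end{equation}
In particular, the map $\Delta_p\to L_p$ has weight $0$.

Verdier duality preserves singular supports and commutes with induction and with $F$. It thus identifies the opposite of $\cO_\lambda$ with $\cO_{-\lambda}$, fixing the labels and exchanging standard and costandard objects. From (\ref{pure1}) for $-\lambda$, we get that
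\begin{equation}\label{pure2}
\Ext^i(L_{p'},\nabla_p)\text{ is pure of weight }i.
\end{equation}

\emph{Step 4.} Lift the isomorphisms $FL_p\simeq L_p$ to the projective covers. We obtain an automorphism of the basic algebra $A$ of $\cO_\lambda$, which fixes the primitive idempotents. Its generalized eigenspaces define an $\mathbb R$-grading of $A$, the degree being the opposite of the weight. The simple, standard and costandard modules are graded in the same way, with $L_p$ in degree $0$.

If $p'\not\prec p$, then $\Ext^1(L_p,L_{p'})$ embeds in $\Ext^1(\Delta_p,L_{p'})$. Otherwise it embeds in $\Ext^1(L_p,\nabla_{p'})$. In both cases it has weight $1$. So $A$ is generated by its primitive idempotents and by elements of degree $1$, and the grading is an $\N$-grading which is semisimple in degree $0$. Now (\ref{pure1}) and (\ref{pure2}) say that the minimal resolutions of $\Delta_p$ and $\nabla_p$ are linear.
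\end{proof}

\section{Characters and wall crossing bijections}

We now compute the polynomials
\[
P_{p',p}(q)=\sum_i\dim\Ext^i(\Delta_{p'},L_p)\,q^i .
\]
By Theorem \ref{koszul}, they describe the graded projective resolutions of the standard objects, and hence they determine the graded decomposition matrix.

\subsection{Canonical bases on the fixed loci}

Let $\beta\in\Pi$. By (\ref{count}), there is a unique simple $\lambda$-module $C_\beta$ on $R_\beta$, and no nonzero $\lambda$-module is supported outside the open orbit. So the self-extension algebra of $C_\beta$ on the stack $[R_\beta/G_\beta]$ is $H^\bullet(B\C^\times)$. By (\ref{count}) again,
\begin{equation}\label{cusp}
\Res_\eta C_\beta=0\quad\text{for every non central cocharacter $\eta$ of $G_\beta$},
\end{equation}
since $\beta$ is not a sum of several integral roots.

Let $\bb=(\beta_1,\dots,\beta_r)$ be a word in $\Pi$ with small sum $u$. We write $C_\bb$ for the complex on $R_u$ induced from $C_{\beta_1}\boxtimes\cdots\boxtimes C_{\beta_r}$, along a cocharacter whose weights on the $r$ blocks are decreasing. By Lemma \ref{support}, each point of its singular support has subrepresentations of dimensions $\beta_1+\cdots+\beta_s$, for all $s$.

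Let $K_u$ be the free $\Z[q^{\pm1}]$-module on the simple $\lambda$-modules on $R_u$. A semisimple complex $N$ has the class $\sum_iq^i[H^iN]$. Let $\ff$ be Lusztig's algebra \cite{Lu2} for the Cartan datum $\Pi$, over $\Q(q)$, where $q$ is the inverse of his parameter. We write $f_\beta$ for its generators, $f_\bb=f_{\beta_1}\cdots f_{\beta_r}$, and $\ff_u$ for the span of the $f_\bb$ with sum $u$. By Lemma \ref{Pi}, $\ff_u$ is a single weight space of $\ff$, or zero.

\begin{proposition}\label{canonical}
For $u$ small, there is an isomorphism $\ff_u\simeq\Q(q)\otimes K_u$ which sends $f_\bb$ to $[C_\bb]$. It sends the canonical basis to the basis of simple modules.
\end{proposition}

\begin{proof}
Define a bilinear form on $K_u$ by $\{S,S'\}=\sum_i\dim\Ext^i(S,S')q^i$ for simple $S$ and $S'$, the extensions being taken on $[R_u/G_u]$. We have $\{S,S'\}\in\delta_{S,S'}+q\N[[q]]$. So the form is positive definite for the ordering of $\Q((q))$ in which $q$ is positive and infinitesimal. The class $[C_\bb]$ is invariant under the involution $q\mapsto q^{-1}$ which fixes the simple modules. It follows that $\{[C_\bb],[C_{\bb'}]\}$ is the Poincar\'e series of $\Ext^\bullet(C_\bb,C_{\bb'})$.

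We compute this space by adjunction and Lemma \ref{mackey}. By (\ref{cusp}) and the definition of $\Pi$, the only nonzero terms come from the permutations $\sigma$ which transform $\bb$ into $\bb'$. Each of them is a shift of $C_{\beta_1}\boxtimes\cdots\boxtimes C_{\beta_r}$, with $d_\sigma=-\sum(\beta_s,\beta_t)$, the sum being over the inversions of $\sigma$. All the $d_\sigma$ have the same parity, so the long exact sequences split and
\[
\{[C_\bb],[C_{\bb'}]\}=(1-q^2)^{-r}\sum_\sigma q^{d_\sigma}.
\]
This is the value of Lusztig's form on $f_\bb$ and $f_{\bb'}$ \cite[\S 1.2]{Lu2}. The algebra $\ff$ is the quotient of the free algebra by the radical of this form. As our form is definite, we obtain an isometric embedding of $\ff_u$ in $\Q(q)\otimes K_u$. By Lemma \ref{Pi} and the Poincar\'e--Birkhoff--Witt theorem, $\dim\ff_u$ is the number of decompositions of $u$ into integral roots. So the embedding is onto, by (\ref{count}).

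If $k\beta$ is small, there is a single simple module $S$ on $R_{k\beta}$. It is the clean extension from an orbit with stabilizer $GL(k)$, so $\{S,S\}=\prod_{j=1}^k(1-q^{2j})^{-1}$. This is the norm of the divided power $f_\beta^{(k)}$, which is a positive multiple of $[S]$. Hence $f_\beta^{(k)}$ maps to $[S]$. It follows that the monomials in divided powers, and so the integral form of $\ff_u$, map into $K_u$.

An element $b$ of the canonical basis thus gives a bar invariant element of $K_u$ whose norm lies in $1+q\Z[[q]]$. Such an element is $\pm[S]$ for a simple $S$. The sign is $+$, because the monomials have non negative coefficients in both bases \cite[\S 14.4]{Lu2}.
\end{proof}

We say that a word $\bb$ is \emph{unstable} if $\theta\cdot(\beta_1+\cdots+\beta_s)>0$ for some $s$.

\begin{lemma}\label{bp}
Let $p\in X^\nu$. There is a unique element $b_p$ of the canonical basis of $\ff_p$ which occurs in no $f_\bb$ with $\bb$ unstable. It corresponds to $S_p$.
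\end{lemma}

\begin{proof}
If $\bb$ is unstable, then $x_p\notin\Sing(C_\bb)$. So the element corresponding to $S_p$ has the required property. For uniqueness, it suffices to show that the unstable monomials span a subspace of codimension at most $1$. By semicontinuity, we may check this at $q=1$, in the enveloping algebra.

Order the roots so that those with $\theta>0$ come first. In a Poincar\'e--Birkhoff--Witt monomial of degree $p$ with several factors, $\theta$ is nonzero on each factor and has sum zero. So it is positive on the first factor, and the monomial is a combination of unstable ones. Only the root vector of the real root $p$ remains.
\end{proof}

We denote by $t_p(\bb)\in\N[q^{\pm1}]$ the coefficient of $b_p$ in $f_\bb$.

\subsection{A combinatorial procedure}

Let $\bb=(\beta_1,\dots,\beta_r)$ be a word in $\Pi$ and let $\kk=(k_1,\dots,k_r)\in\Z^r$. We write $\bb[\kk]$ for the word obtained by listing the $\beta_s[k_s]$ by increasing values of $k_s$, and by increasing $s$ in case of equality. We set
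\[
d(\bb,\kk)=-\sum_{s<t}\ \sum_{j\in J(k_s-k_t)}(\beta_s[j],\beta_t),
\]
where
\[
J(m)=\{j\in\Z\mid 0<j<m\ \text{ or }\ m<j\le0\}.
\]
Let $\mathcal F$ be the free $\Z[q^{\pm1}]$-module with basis $|p\rangle$, $p\in X^\nu$.

\begin{definition}
For $p\in X^\nu$, write $b_p=\sum_\bb a_\bb f_\bb$ with $a_\bb\in\Q(q)$, and set
\begin{equation}\label{formula}
A_p=\sum_\bb a_\bb\sum_{p'\in X^\nu}\ \sum_{\substack{\kk\in\Z^r\\ \beta_1[k_1]+\cdots+\beta_r[k_r]=p'}}q^{d(\bb,\kk)}\,t_{p'}(\bb[\kk])\ |p'\rangle .
\end{equation}
\end{definition}

\begin{theorem}\label{main}
\begin{enumerate}
\item The vector $A_p$ lies in $|p\rangle+\sum_{c(p')<c(p)}\N[q^{\pm1}]\,|p'\rangle$, and does not depend on the chosen expression of $b_p$.
\item Consider the involution of $\mathcal F$ which fixes each $A_p$ and sends $q$ to $q^{-1}$. Then $\sum_{p'}P_{p',p}(q)|p'\rangle$ is the unique invariant vector in $|p\rangle+\sum_{p'}q\Z[q]\,|p'\rangle$.
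\item In the Grothendieck group of $\cO_\lambda$, we have $[L_p]=\sum_{p'}P_{p',p}(-1)[\Delta_{p'}]$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a semisimple complex $M$ with cohomology in $\cP$, we set
\[
\ch M=\sum_{p',i}\dim T^i_{p'}(M)\,q^i\,|p'\rangle .
\]
It only depends on $\pi M$. By Theorem \ref{standard}, $\ch L_p=\sum_{p'}P_{p',p}(q)|p'\rangle$.

We first show that $A_p=\ch\Ind_pS_p$. By Lemma \ref{bp} and linearity, it suffices to prove that $\ch\Ind_pC_\bb$ is the coefficient of $a_\bb$ in (\ref{formula}). Choose rational numbers $1>\varepsilon_1>\cdots>\varepsilon_r\ge0$, and let $\xi$ be obtained from $\xi_p$ by adding $\varepsilon_s$ to the degrees of the $s$-th block. (A multiple of $\xi$ is a cocharacter.) By transitivity,
\[
\Ind_pC_\bb=\Ind_\xi(C_{\beta_1}\boxtimes\cdots\boxtimes C_{\beta_r}).
\]

We apply Lemma \ref{mackey} with $\xi'=\xi_{p'}$. A double coset amounts to a second grading on each block, compatible with the first one, the total dimension being $p'$. By (\ref{cusp}), the term vanishes unless the two gradings differ by a constant $k_s$ on each block. So the nonzero terms are indexed by the $\kk$ of (\ref{formula}). The remaining induction is along the cocharacter with weight $\varepsilon_s-k_s$ on the $s$-th block, and it gives $C_{\bb[\kk]}$.

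Let us compute the shift. The two cocharacters have the same weights on the maps from a block to itself. For $s<t$, consider the part of $\T$ made of the maps from block $s$ to block $t$ which have weight $j$ for $\xi_p$, and of the maps from block $t$ to block $s$ which have weight $-j$. Its dimension is $-(\beta_s[j],\beta_t)$. Up to a common sign, its weights for the two cocharacters are
\[
j+\varepsilon_t-\varepsilon_s\qquad\text{and}\qquad j+k_t-k_s .
\]
They have strictly opposite signs exactly when $j\in J(k_s-k_t)$. Hence $d_w=d(\bb,\kk)$.

All the terms are pure of weight $0$, with the convention on Tate twists made in the proof of Theorem \ref{koszul}. So the connecting maps between their cohomology sheaves vanish. By Proposition \ref{canonical}, the graded multiplicity of $S_{p'}$ in $C_{\bb[\kk]}$ is $t_{p'}(\bb[\kk])$. This proves that $A_p=\ch\Ind_pS_p$.

By Theorem \ref{standard} (2), we now have
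\[
A_p=\ch L_p+\sum_{c(p')<c(p)}m_{p'}(q)\ch L_{p'},
\]
with $m_{p'}(q)=m_{p'}(q^{-1})\in\N[q^{\pm1}]$. In a highest weight category, $P_{p,p}=1$, and for $p'\neq p$ the polynomial $P_{p',p}$ lies in $q\N[q]$ and vanishes unless $p'\prec p$. This gives (1), and shows by induction that $\ch L_p$ is invariant. As the involution is unitriangular, an invariant vector in $\sum q\Z[q]|p'\rangle$ is zero. This gives (2).

Finally, $\lambda$ and $-\lambda$ have the same set $\Pi$, and so the same polynomials. By Verdier duality, $P_{p',p}$ is then also the Poincar\'e polynomial of $\Ext^\bullet(L_p,\nabla_{p'})$. The classes of the $\Delta_{p'}$ and of the $\nabla_{p'}$ are dual bases for the Euler form, whence (3).
\end{proof}

In practice, one computes $\ch L_p$ by increasing values of $c(p)$. Starting from $A_p$, one subtracts bar invariant multiples of the vectors already obtained until the other coefficients lie in $q\Z[q]$.

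\begin{corollary}\label{endo}
Let $p\in(X^n)^\nu$ and $p'\in(X^{n'})^\nu$. If $n\neq n'$, then $P_{p',p}=0$. If $n=n'$, then $P_{p',p}$ is the corresponding polynomial for the category $\cO$ of $X^n$ at the parameter $0$. Thus $\cO_\lambda$ is a direct sum of categories indexed by $\mathcal N$, with the same graded decomposition matrices as the integral categories $\cO$ of the varieties $X^n$.
\end{corollary}

\begin{proof}
Formula (\ref{formula}) only involves shifts of the letters of $\bb$, so it preserves $n$. It only depends on the Cartan datum $\Pi$, on the action of $\Z$ on it and on the numbers $\theta\cdot\beta$. By Proposition \ref{fixed}, Theorem \ref{main} also applies to $X^n$ at the parameter $0$. There all roots are integral, so that the letters are the vertices of the covering quiver of $Q_\lambda$. The data are therefore the same.

For the direct sum decomposition, recall from the proof of Theorem \ref{koszul} that $\Ext^1(L_p,L_{p'})$ embeds in $\Ext^1(\Delta_p,L_{p'})$ or in $\Ext^1(L_p,\nabla_{p'})$.
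\end{proof}

\begin{example}
In Example \ref{jordan}, take $e=N$ and $\theta_1<0$, and put $\alpha=\alpha_{\infty,0}$. There are $Nr$ integers $k$ with $(\beta[k],\alpha)=-1$, and for the others this pairing is zero. List them in increasing order, and let $p_1,\dots,p_{Nr}$ be the corresponding fixed points $\beta[k]+\alpha$.

The word $(\alpha,\beta[k])$ is unstable, so $b_{\beta[k]+\alpha}=f_{\beta[k]}f_\alpha$. In (\ref{formula}) we must have $k_2=0$, and the word $\bb[\kk]$ is unstable if $k_1>0$. For $k_1\le0$, the integer $d(\bb,\kk)$ counts the elements of our list in the interval $(k+k_1,k]$. Hence
\[
A_{p_i}=\sum_{j\le i}q^{i-j}|p_j\rangle=\ch L_{p_i}.
\]
These are the polynomials of $T^*\mathbb P^{Nr-1}$, in agreement with Losev's description of this block \cite{LoG}. For $r=1$, we recover the characters of the simple modules of the Cherednik algebra of $\mathfrak S_N$ labelled by hooks.
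\end{example}

\subsection{Wall crossing bijections}

Let $\theta$ and $\theta'$ be two stability parameters whose chambers are opposite with respect to a common face, for instance two chambers separated by a single wall. We add $\theta$ or $\theta'$ to the notation. The set $X^\nu$, viewed as a set of gradings, is the same for both.

The wall crossing functor of \cite{BL} is $\mathfrak{WC}=\pi^{\theta'}\circ(\pi^\theta)^!$. By \cite{LoW}, it induces a perverse equivalence between the two categories $\cO$. This defines the \emph{wall crossing bijection} $\mathfrak{wc}$ of $X^\nu$. For a suitable ordering of $X^\nu$, the class of $\mathfrak{WC}(L_p^\theta)$ is $\pm[L^{\theta'}_{\mathfrak{wc}(p)}]$ plus a combination of the $[L^{\theta'}_{\mathfrak{wc}(p')}]$ with $p'$ before $p$.

\begin{theorem}\label{wall}
The bijection $\mathfrak{wc}$ is the unique permutation $\sigma$ of $X^\nu$ such that the entries $(\sigma(p),p)$ of the matrix
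\[
P^{\theta'}(-1)^{-1}P^{\theta}(-1)
\]
are all nonzero. It preserves each $(X^n)^\nu$, and there it coincides with the wall crossing bijection of $X^n$ at the parameter $0$.
\end{theorem}

\begin{proof}
The characteristic cycle of $\cQ_p^\theta$ is the cycle of the Koszul complex of the moment map on $W_p$, so it does not depend on $\theta$. As there are finitely many orbits, each with at most one irreducible local system, a class of $\lambda$-modules on $R_p$ is determined by its characteristic cycle. Hence $\cQ_p^\theta$ and $\cQ_p^{\theta'}$ have the same class. By Theorem \ref{standard},
\[
[\mathfrak{WC}(\Delta_p^\theta)]=[\pi^{\theta'}\Ind_p\cQ_p^\theta]=[\pi^{\theta'}\Ind_p\cQ_p^{\theta'}]=[\Delta_p^{\theta'}].
\]
By Theorem \ref{main} (3), the matrix in the statement is therefore the matrix of $\mathfrak{WC}$ in the bases of simple objects. Once its rows are permuted by $\mathfrak{wc}$, it is triangular with diagonal entries $\pm1$. This characterizes $\mathfrak{wc}$. The last claim follows from Corollary \ref{endo}.
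\end{proof}

\begin{remark}
Suppose that $Q$ is a framed cyclic quiver and that the total weight of the cycle is nonzero. Away from $\infty$, the quiver $\widetilde Q$ is a union of lines and its roots are segments. So the unframed part of $Q_\lambda$ is a union of cyclic quivers and of quivers of type $A$. Corollary \ref{endo} then expresses the characters at any rational parameter, for any framing, through the integral categories studied in \cite{We1}. For a one-dimensional framing, the bijections of Theorem \ref{wall} are those of \cite{LoS,JL}.
\end{remark}

\end{document}
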